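\documentclass[11pt]{amsart}
\usepackage{geometry,amssymb,hyperref}
\numberwithin{equation}{section}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Jj}{\mathcal{J}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Vv}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\ninv}{\mathrm{ninv}}
\newcommand{\inv}{\mathrm{inv}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ld}{ld}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
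\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}

\begin{document}

\title[MMP for foliations and distributions on lc varieties]{Minimal model program for foliations and distributions on log canonical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the cone theorem, the contraction theorem, the existence of flips, and the base-point-freeness theorem for log canonical foliations of any rank on log canonical varieties of any dimension. No integrability is needed: the results hold for every log canonical saturated subsheaf of the tangent sheaf. We also construct Mori fiber spaces, and good minimal models in the presence of an ample polarization.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The ground field is $\mathbb C$.

Liu, Meng, and Xie \cite[Theorems 1.2, 1.3]{LMX24} constructed the minimal model program (MMP) for a log canonical (lc) foliation under two hypotheses: the leaves are algebraic, and the ambient variety is klt. We remove the first hypothesis and weaken the second.

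\begin{thm}\label{thm: simple}
Let $X$ be a projective variety with lc singularities and $\Ff$ an lc foliation of arbitrary rank on $X$. Then one can run a $K_\Ff$-MMP.
\end{thm}

\noindent\textbf{History.} For the foliated MMP in dimensions two and three, see \cite{McQ08,CS21} and the survey \cite{CS26}. For algebraically integrable foliations, the cone theorem is due to \cite{ACSS21}. Contractions and flips were obtained in \cite{CHLX23} for dlt foliations, in \cite{LMX24} for lc foliations on klt varieties, and in \cite[Theorem 2.3.1]{CHL+25} on potentially klt varieties. The closest recent work is a preprint of Liu \cite{Liu26}, which proves the existence of minimal models for pseudo-effective lc foliated triples of arbitrary rank on potentially klt projective varieties. (We quote this statement from \cite[\S1]{Tra26} and do not use it.)

Our results go beyond these statements in two directions. The ambient variety may be lc without being potentially klt, and the subsheaf $\Ff\subset T_X$ need not be closed under the Lie bracket.

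\medskip
\noindent\textbf{MMP for lc distributions on lc varieties.} A \emph{distribution} is a saturated subsheaf $\Ff\subset T_X$. Triples $(X,\Ff,B)/U$ and their singularities are defined as for foliations; see Section \ref{sec: prelim}. We write $\Delta^\ninv$ for the non-invariant part of a divisor $\Delta$.

\begin{defn}\label{defn: admissible}
Let $(X,\Ff,B)/U$ be a triple. An $\Rr$-divisor $\Delta\geq0$ is \emph{compatible} if $(X,\Delta)$ is lc and $\Delta^\ninv\leq B$ near the generic point of each lc center of $(X,\Delta)$. The triple is \emph{admissible} if it is lc and has a compatible divisor.
\end{defn}

Thus an lc triple is admissible if $(X,\Delta)$ is lc for some $0\leq\Delta\leq B$. It is also admissible if $X$ is potentially klt, since a klt pair has no lc centers.

\begin{thm}\label{thm: main}
Let $(X,\Ff,B)/U$ be an admissible triple and $K:=K_\Ff+B$.
\begin{enumerate}
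\item (Cone theorem) Every $K$-negative extremal ray of $\overline{NE}(X/U)$ is spanned by a rational curve $C$ with $-K\cdot C\leq2\dim X$. For each ample$/U$ $\Rr$-divisor $A$, only finitely many of these rays are $(K+A)$-negative.
\item (Contraction theorem) Every such ray $R$ is $(K_X+\Delta)$-negative for some compatible $\Delta$. In particular, it has a contraction $X\to T$ over $U$, and line bundles of degree zero on $R$ descend to $T$.
\item (Existence of flips) If $X\to T$ is birational, then $K$ has an ample model $X^+$ over $T$, and the induced triple on $X^+$ is admissible.
\end{enumerate}
In particular, one can run a $K$-MMP$/U$.
\end{thm}

By (2), each step of this MMP is a step of the MMP of an ordinary lc pair; compare \cite[Question 6.5]{CS26}.

\medskip
\noindent\textbf{Base-point-freeness, good minimal models, and Mori fiber spaces.}

\begin{thm}\label{thm: bpf}
Let $(X,\Ff,B)/U$ be an admissible triple and $A$ an ample$/U$ $\Rr$-divisor such that $H:=K_\Ff+B+A$ is nef$/U$. Let $s$ be a positive integer such that $sA-(K_X+\Delta)$ is ample$/U$ for some compatible $\Delta$. Then $sH-(K_X+\Delta')$ is ample$/U$ for some compatible $\Delta'$.

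In particular, $H$ is semi-ample$/U$. If $H$ is Cartier, then $\Oo_X(mH)$ is generated over $U$ for all $m\gg0$.
\end{thm}

\begin{thm}\label{thm: gmm}
Let $(X,\Ff,B)/U$ be an admissible triple and $A$ an ample$/U$ $\Rr$-divisor. There is a finite sequence of steps of a $(K_\Ff+B)$-MMP$/U$ with scaling of $A$ that ends with a good minimal model or a Mori fiber space of $K_\Ff+B+A$ over $U$.

In particular, if $K_\Ff+B$ is not pseudo-effective$/U$, then it has a Mori fiber space over $U$.
\end{thm}

\noindent\textbf{Fano distributions.} The next statement extends \cite[Theorem 1.9]{LMX24} and \cite[Theorem C]{CHL+25}.

\begin{cor}\label{cor: fano}
Let $(X,\Ff,B)$ be a projective admissible triple with $-(K_\Ff+B)$ ample. Then $-(K_X+\Delta)$ is ample for some lc pair $(X,\Delta)$, and $X$ is of Fano type if it is potentially klt. In particular, a smooth projective variety whose tangent bundle has a subbundle with ample determinant is of Fano type.
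\end{cor}

\noindent\textbf{Idea of the proof.} A distribution has no leaves to work with, and we have no resolution of its singularities. We use two other results instead. Here $\sigma_E$ denotes the asymptotic order of vanishing over $U$, and $\ld$ the log discrepancy.

\begin{thm}\label{thm: comparison}
Let $(Y,\Delta)/U$ be a log smooth lc pair with $K_Y+\Delta$ pseudo-effective$/U$, and let $\Ff$ be any distribution on $Y$. Then $K_\Ff+\Delta^\ninv$ is pseudo-effective$/U$, and for every prime divisor $E$ on $Y$,
$$\sigma_E(K_\Ff+\Delta^\ninv)\leq\sigma_E(K_Y+\Delta)+(1-\epsilon_\Ff(E))(1-\mult_E\Delta).$$
\end{thm}

The pseudo-effectivity is due to Campana and P\u{a}un \cite{CP19}; the point is the inequality. We prove it by applying the Bochner formula to metrics with prescribed Ricci curvature, a method of Enoki \cite{Eno88} and Guenancia \cite{Gue16}. The error terms are controlled by the special Fujita approximations of Li and Trusiani \cite{Li21,Tru26}.

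\begin{thm}\label{thm: lc member}
Let $(X,\Delta)/U$ be an lc pair and $D$ a pseudo-effective$/U$ $\Rr$-Cartier divisor with $\sigma_E(D)\leq\ld(E;X,\Delta)$ for every prime divisor $E$ over $X$. Then for every ample$/U$ $\Rr$-divisor $A$ there is $0\leq\Gamma\sim_{\Rr,U}D+A$ such that $(X,\Delta+\Gamma)$ is lc.
\end{thm}

For klt pairs this is a known consequence of the theory of multiplier ideals (cf. \cite{JM12,CDB13}). The difficulty for lc pairs is that $D+A$ is not known in advance to have any member avoiding the lc centers.

Call $L$ \emph{adjoint} if $L-(K_X+\Delta)$ is ample$/U$ for some compatible $\Delta$. The two theorems imply that if $L$ is nef and adjoint, then $L+\frac12(K_\Ff+B)$ is adjoint. Starting from a very positive $L$ and iterating, in the spirit of Siu's induction \cite{Siu98}, we reduce everything to the MMP for lc pairs.

\medskip
\noindent\textit{Sketch of the paper.} Section \ref{sec: prelim} fixes notation and records known results. Sections \ref{sec: negative} and \ref{sec: member} prove Theorems \ref{thm: comparison} and \ref{thm: lc member}. Section \ref{sec: adjoint} studies adjoint divisors, and Section \ref{sec: proof} proves the remaining theorems. Section \ref{sec: further} states what is left open.

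\section{Preliminaries}\label{sec: prelim}

\subsection{Notation} We follow \cite{KM98,BCHM10}. The symbol $X/U$ denotes a projective morphism of quasi-projective varieties with $X$ normal. We write $D=D_+-D_-$ for the positive and negative parts of a divisor. For $D$ big$/U$ and $v$ a divisorial valuation, put
$$\sigma_v(D):=\inf\{v(D')\mid0\leq D'\sim_{\Rr,U}D\}.$$
For $D$ pseudo-effective$/U$, put $\sigma_v(D):=\lim_{\delta\to0^+}\sigma_v(D+\delta A)$ with $A$ ample$/U$. Adding a nef$/U$ divisor does not increase $\sigma_v$.

\subsection{Distributions} A distribution $\Ff$ on $X$ has a canonical divisor $K_\Ff$, with $\Oo_X(-K_\Ff)\cong\det\Ff$, and induces a distribution $\Ff_Y$ on each birational model $Y$. A prime divisor $E\subset Y$ is \emph{invariant} if $\Ff_Y\subset T_Y(-\log E)$ at its generic point. We set $\epsilon_\Ff(E)=0$ in this case and $\epsilon_\Ff(E)=1$ otherwise. Every divisor splits accordingly as $D=D^\inv+D^\ninv$.

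A \emph{triple} $(X,\Ff,B)/U$ consists of $X/U$, a distribution $\Ff$, and an $\Rr$-divisor $B\geq0$ with $K_\Ff+B$ $\Rr$-Cartier. For a birational morphism $h\colon Y\to X$ write $K_{\Ff_Y}+B_Y=h^*(K_\Ff+B)$ and $a(E,\Ff,B):=-\mult_EB_Y$. The triple is \emph{lc} if $a(E,\Ff,B)\geq-\epsilon_\Ff(E)$ for all $E$.

\subsection{Known results}

\begin{thm}[{\cite[Theorem 1.3]{CP19}}]\label{thm: cp}
Let $(Y,\Delta)$ be a projective log smooth lc $\Qq$-pair with $K_Y+\Delta$ pseudo-effective. Then $K_\Ff+\Delta^\ninv$ is pseudo-effective for every distribution $\Ff$ on $Y$.
\end{thm}

The cited theorem says that quotients of the orbifold cotangent sheaf have non-negative degree on movable classes of $Y$. We apply it to the dual of the subsheaf induced by $\Ff$. At a general point of a component $\{z_1=0\}$ of coefficient $a$, the orbifold tangent sheaf is generated by $z_1^a\partial_1,\partial_2,\dots,\partial_n$. So the determinant in question is $K_\Ff+\Delta^\ninv$, whether or not $\Ff$ is integrable.

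\begin{thm}\label{thm: lc pairs}
Let $(X,\Delta)/U$ be an lc pair.
\begin{enumerate}
\item \cite[Theorems 1.1, 13.1, 17.1]{Fuj11} Each $(K_X+\Delta)$-negative extremal ray is spanned by a rational curve $C$ with $-(K_X+\Delta)\cdot C\leq2\dim X$. It has a contraction, to which line bundles of degree zero on $C$ descend. If $H$ is nef$/U$ and $sH-(K_X+\Delta)$ is ample$/U$ for some $s>0$, then $H$ is semi-ample$/U$. If $H$ is also Cartier, then $\Oo_X(mH)$ is generated over $U$ for $m\gg0$.
\item \cite{Bir12,HX13}, \cite[Theorem 1.1]{Has19} If $X\to U$ is birational, $K_X+\Delta\sim_{\Rr,U}0$, and $0\leq\Xi\leq\Delta$ is $\Rr$-Cartier, then $(X,\Delta-\Xi)$ has an ample model over $U$. In particular, an lc pair has an ample model over any birational contraction of a negative extremal ray.
\item \cite[Theorems 1.5, 1.7]{HH20}, \cite[Lemma 5.4]{LMX24} Suppose that $\Delta\geq A\geq0$ with $A$ ample$/U$. Then some $(K_X+\Delta)$-MMP$/U$ terminates. If $H\geq0$, $(X,\Delta+H)$ is lc, and $K_X+\Delta+H$ is nef$/U$, then some such MMP with scaling of $H$ terminates.
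\end{enumerate}
\end{thm}

\begin{thm}[{\cite[Theorem 3.2]{Amb03}, \cite[Theorem 5.6.2]{Fuj17}}]\label{thm: af}
Let $(T,\Theta)$ be an embedded simple normal crossing (snc) pair with coefficients in $[0,1]$. Let $f\colon T\to X$ be projective, and let $L$ be a Cartier divisor with $L-(K_T+\Theta)$ $f$-semi-ample.
\begin{enumerate}
\item Each associated point of $R^qf_*\Oo_T(L)$ is the generic point of the image of a stratum of $(T,\lfloor\Theta\rfloor)$.
\item Suppose that $X$ is projective over an affine variety and that $L-(K_T+\Theta)$ is $\Rr$-linearly equivalent to a semi-ample divisor plus the pullback of an ample one. Then $H^p(X,R^qf_*\Oo_T(L))=0$ for $p>0$.
\end{enumerate}
\end{thm}

In (2), the semi-ample summand is absorbed into $\Theta$ by Bertini's theorem.

\section{Negative parts of canonical divisors}\label{sec: negative}

In this section we prove Theorem \ref{thm: comparison}. Throughout, $n=\dim Y$.

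\subsection{Two approximation lemmas} The first lemma is the existence of special Fujita approximations, conjectured by Li \cite{Li21} and proved by Trusiani \cite{Tru26}. We include a short proof of the form we need.

\begin{lem}\label{lem: fujita}
Let $G$ be a big $\Qq$-divisor on a smooth projective variety $Y$, let $Z\subsetneq Y$ be closed, and let $\varepsilon>0$. There are a resolution $f\colon Y'\to Y$ and a decomposition $f^*G=P+N$, with $P$ ample and $N\geq0$, such that $\Exc(f)\cup\Supp N\cup f^{-1}(Z)$ is an snc divisor and
$$P^n>\vol(G)-\varepsilon,\qquad(K_{Y'/Y}+N)\cdot P^{n-1}<\varepsilon.$$
\end{lem}
\begin{proof}
It suffices to obtain the two inequalities with $P$ nef and big. Indeed, they persist on higher models, and on a suitable one Kodaira's lemma lets us move a small effective divisor from $P$ to $N$.

By \cite[Theorem A, Corollary 3.4]{BFJ09}, $\vol$ is $C^1$ on the big cone. Moreover, for fixed $\xi\in N^1(Y)$,
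\begin{equation}\label{eq: siu}
\vol(M+tf^*\xi)\geq M^n+ntM^{n-1}\cdot f^*\xi-O(t^2),
\end{equation}
uniformly over all $f$ and all nef $M$ bounded above by the pullback of a fixed divisor.

For an integer $\lambda\gg0$, take a Fujita approximation $f^*(G-K_Y/\lambda)=M+F$ with $M$ semi-ample, $F\geq0$, and $(M^n)^{1/n}\geq\vol(G-K_Y/\lambda)^{1/n}-\lambda^{-2}$. By \eqref{eq: siu}, $\vol(M+K_{Y'}/\lambda)\geq\vol(G)-o(1)$. By \cite{BCHM10}, $K_{Y'}+\lambda M$ has an ample model. So after blowing up,
$$M+K_{Y'}/\lambda=P+F',$$
where $P$ is semi-ample with the same volume, $F'\geq0$, and $F'\cdot P^{n-1}=0$. The divisor $N:=f^*G-P=F+F'-K_{Y'/Y}/\lambda$ is effective by the negativity lemma. Hence $P^n\leq\vol(G)$, and $P^n\to\vol(G)$ as $\lambda\to\infty$.

Applying \eqref{eq: siu} to $P$, with both signs of $t$, gives $nP^{n-1}\cdot f^*\xi\to d\vol_G(\xi)$. For $\xi=G$ this says $N\cdot P^{n-1}\to0$. By the Khovanskii--Teissier inequality,
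\begin{align*}
K_{Y'}\cdot P^{n-1}&=\lambda(P^n-M\cdot P^{n-1})\\
&\leq\lambda(P^n)^{1-\frac1n}\bigl(\vol(G)^{\frac1n}-\vol(G-K_Y/\lambda)^{\frac1n}+\lambda^{-2}\bigr).
\end{align*}
The right side tends to $\frac1nd\vol_G(K_Y)=\lim f^*K_Y\cdot P^{n-1}$. Thus $K_{Y'/Y}\cdot P^{n-1}\to0$.
\end{proof}

For a $\Qq$-divisor $D$ with a smooth hermitian metric, $|s_D|$ is the norm of its canonical multisection and $c(D)$ is its curvature form. So $dd^c\log|s_D|^2=[D]-c(D)$. For a volume form $\nu$ put $\Ric\nu:=-dd^c\log\nu$. We use freely that, for a smooth closed form $\gamma$, the $\gamma$-psh functions with supremum zero are bounded in $L^1$.

Let $(Y',\omega')$ be a compact K\"ahler manifold, $\sum D_i$ an snc divisor with $|s_i|:=|s_{D_i}|\leq1$, and $\nu=\prod|s_i|^{2b_i}dV$ with $b_i>-1$. A \emph{cone metric} is a current $\omega'+dd^cu$, with $u$ bounded, which is a K\"ahler metric off $\sum D_i$ and is locally quasi-isometric to $\sum|z_i|^{2\min(b_i,0)}\sqrt{-1}dz_i\wedge d\bar z_i$. Here $b_i=0$ for the coordinates that do not define a component.

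\begin{lem}\label{lem: cone}
Fix $\tau>0$. There is a cone metric $\omega_c$ with the following property. For every $\varepsilon>0$ there are a cone metric $\omega=\omega'+dd^cu$ and a smooth form $\xi\geq0$ such that, off $\sum D_i$,
$$e^{\tau u}\nu\leq\omega^n\leq e^{\tau u}\nu+\varepsilon\omega_c^n,\qquad\Ric\omega\leq\Ric\nu+\tau\omega'+\xi,\qquad\int\xi\wedge\omega^{n-1}\leq\varepsilon.$$
\end{lem}
\begin{proof}
For $\delta\in(0,1]$, define $\nu_\delta\geq\nu$ by replacing $|s_i|^{2b_i}$ with $(|s_i|^2+\delta)^{b_i}$ whenever $b_i>0$. The equation $(\omega'+dd^cu)^n=e^{\tau u}\nu_\delta$ has a bounded solution \cite[Theorem 4.1]{EGZ09}, and $\omega=\omega'+dd^cu$ is a cone metric \cite[Theorem A]{GP16}. Let $\omega_c$ be the solution for $\delta=1$.

Since $\int e^{\tau u}\nu\leq\int\omega'^n$, the function $u$ is bounded above independently of $\delta$. As $(\nu_\delta-\nu)/\nu_1\to0$ uniformly, the first assertion holds for small $\delta$. The function $\log(1+\delta e^t)$ is convex in $t=-\log|s_i|^2$. This gives the second assertion with $\xi=C\sum_i\frac{\delta}{|s_i|^2+\delta}\omega'$, where $C$ is independent of $\delta$.

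The densities $e^{\tau u}\nu_\delta/dV$ are bounded in $L^p$ for some $p>1$, so the oscillation of $u$ is bounded \cite{Kol98}. By the Chern--Levine--Nirenberg inequality, $\int-\log|s_i|^2\,\omega'\wedge\omega^{n-1}$ is bounded. Splitting the integral at $|s_i|^2=\sqrt\delta$ gives $\int\xi\wedge\omega^{n-1}=O(1/|\log\delta|)$.
\end{proof}

\subsection{The Bochner estimate}

\begin{prop}\label{prop: bochner}
Let $\Ff$ be a distribution on a smooth projective variety $Y$. Let $(Y,\Theta)$ be a sub-klt $\Qq$-pair with $M:=-(K_Y+\Theta)$ ample, and let $\Lambda\geq0$ be a $\Qq$-divisor with $\Lambda\geq\Theta^\ninv$. If $G:=K_\Ff+\Lambda+M$ is big, then for every prime divisor $E$ on $Y$,
$$\sigma:=\sigma_E(G)\ \leq\ b:=1-\epsilon_\Ff(E)+\mult_E(\Lambda-\Theta).$$
\end{prop}
\begin{proof}
\noindent\textbf{Step 1}. We fix the data on $Y$.

Fix $\rho>0$ and a smooth form $\gamma\in c_1(G)$. On a suitable log resolution $Y_0\to Y$, the pullback of $G$ is an ample divisor plus an effective divisor $N_0$ with $\mult_EN_0<\sigma+\rho$. We may assume that $N_0$, the exceptional locus, and the preimages of $E$, $\Supp\Theta$, and $\Supp\Lambda$ lie in an snc divisor $\sum Z_j$. Let $Y^\circ\subset Y$ be its complement.

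For suitable metrics and small $\delta_0>0$, the function
$$\psi:=\log|s_{N_0}|^2-\delta_0\sum\log(-\log|s_{Z_j}|^2)$$
is non-positive, and $\omega_1:=\gamma+dd^c\psi$ is a K\"ahler metric of Poincar\'e type on $Y^\circ$.

Fix a coordinate polydisc around a general point of $E=\{z_1=0\}$, with closure in $Y^\circ\cup E$. We require that $\Ff$ be a subbundle there, and that $dz_1|_\Ff$ be nowhere zero if $E$ is not invariant. On this polydisc, $\psi\geq(\sigma+\rho)\log|z_1|^2-O(1)$.

Next fix a rational $\tau\in(0,1)$ such that $M+\tau G$ contains a K\"ahler form $\eta$. Choose $\mu=|s_\Theta|^{-2}dV$ with $\Ric\mu=\eta-\tau\gamma$ on $Y^\circ$. Since $(Y,\Theta)$ is sub-klt,
\begin{equation}\label{eq: decay}
\mu/\omega_1^n\to0\quad\text{at the boundary of }Y^\circ.
\end{equation}
Let $r$ be the rank of $\Ff$ and $\theta\in H^0(Y,\bigwedge^rT_Y\otimes\Oo(K_\Ff))$ the section defining $\Ff$. Choose metrics with $\eta+c(K_\Ff)+c(\Lambda)=(1+\tau)\gamma$.

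Below, constants $C,C_1$ depend only on the data of this step. Constants $C_0$ are in addition independent of $\tau$.

\medskip\noindent\textbf{Step 2}. We choose a metric on a Fujita approximation.

Take $f^*G=P+N$ as in Lemma \ref{lem: fujita}, with $Z=Y\setminus Y^\circ$ and $P^n\geq\frac12\vol(G)$. Let $\sum D_i$ be the resulting snc divisor and $\Omega\subset Y^\circ$ its complement. Choose a K\"ahler form $\omega'\in c_1(P)$ and a metric with $f^*\gamma=\omega'+c(N)$ and $|s_N|\leq1$.

Apply Lemma \ref{lem: cone} to $\nu=|s_N|^{2\tau}f^*\mu$, whose exponents are
$$b_i=\ld(D_i;Y,\Theta)-1+\tau\mult_{D_i}N>-1.$$
Write $\omega_c=\omega'+dd^cu_c$ with $u_c\leq0$. Choose $\kappa\in(0,\frac12)$ and $\varepsilon\leq\frac12(\kappa/4)^n$, and let $\omega,u,\xi$ be given by the lemma. Put
$$\varphi:=u+\log|s_N|^2,\qquad\psi':=(1-\kappa)\psi+\kappa(u_c+\log|s_N|^2)\leq0.$$
On $\Omega$ we have $\omega=\gamma+dd^c\varphi$ and $\omega_2:=\gamma+dd^c\psi'=(1-\kappa)\omega_1+\kappa\omega_c$. Moreover,
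\begin{equation}\label{eq: ma}
e^{\tau\varphi}\mu\leq\omega^n\leq e^{\tau\varphi}\mu+\varepsilon\omega_c^n,\qquad\Ric\omega\leq\eta+\xi.
\end{equation}
The function $\varphi$ descends to a $\gamma$-psh function on $Y$, and $\frac14\vol(G)\leq\int e^{\tau\varphi}\mu\leq\vol(G)$. Hence $|\sup\varphi|\leq C$.

\medskip\noindent\textbf{Step 3}. We derive a differential inequality.

On $\Omega$, define
$$\Psi:=\log|\theta|_\omega^2+\log|s_\Lambda|^2,\qquad w:=\Psi+\psi'-(2+\tau)\varphi.$$
At a point where $\theta\neq0$, let $e_1,\dots,e_r$ be an $\omega$-orthonormal basis of $\Ff$. The Bochner formula gives
$$\tr_\omega dd^c\log|\theta|^2_\omega\geq-\sum_{j=1}^r\Ric\omega(e_j,\bar e_j)-\tr_\omega c(K_\Ff)\geq-\tr_\omega(\eta+\xi+c(K_\Ff)),$$
where we used $\eta+\xi\geq0$. In the Laplacian of $w$ the terms in $\gamma$ cancel, and we obtain
\begin{equation}\label{eq: laplace}
\tr_\omega dd^cw\geq\tr_\omega\omega_2-3n-\tr_\omega\xi.
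\end{equation}

Consider a point where $\tr_\omega\omega_2\leq4n$. There $\omega\geq\omega_1/8n$, and $\omega^n\geq4^{-n}\omega_2^n\geq2\varepsilon\omega_c^n$. By \eqref{eq: ma},
$$8^{-n}\omega_1^n\leq\omega^n\leq2e^{\tau\varphi}\mu.$$
Since $\varphi\leq C$, \eqref{eq: decay} shows that the point lies in a fixed compact subset of $Y^\circ$. It also follows that $\varphi\geq-C$ and $\omega\leq C\omega_1$ there. Thus $w\leq C_1$ at this point. By \eqref{eq: laplace},
\begin{equation}\label{eq: subharmonic}
dd^cw\wedge\omega^{n-1}\geq\omega^n-\xi\wedge\omega^{n-1}\quad\text{on }\{w>C_1\}.
\end{equation}

\medskip\noindent\textbf{Step 4}. We show that
\begin{equation}\label{eq: measure}
\int_{\{w>C_1+1\}}\omega^n\leq3(K_{Y'/Y}+N)\cdot P^{n-1}+\varepsilon.
\end{equation}

Write a local generator of $\det\Ff_{Y'}$ as $\sum g_I\partial_I$. If $D_i=\{z_i=0\}$ is invariant, then $z_i$ divides $g_I$ whenever $i\in I$. As $\omega$ is a cone metric, $\Psi+\sum p_i\log|s_i|^2$ is therefore bounded above, where
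$$p_i:=a(D_i,\Ff,\Lambda)+\epsilon_\Ff(D_i)\max(0,-b_i).$$
If $D_i$ is not exceptional, then $p_i\leq0$, because $\Lambda\geq0$ and $\Lambda\geq\Theta^\ninv$. Suppose that $D_i$ is exceptional, and let $k_i:=\mult_{D_i}K_{Y'/Y}\geq1$. The contraction of $\theta$ with a local holomorphic volume form on $Y$ pulls back to a holomorphic form, so $a(D_i,\Ff,0)\leq k_i$. Hence $p_i\leq k_i+1\leq2k_i$.

Take any numbers $q_i>3\mult_{D_i}(K_{Y'/Y}+N)$. Let $\chi$ be smooth and convex, with $\chi=0$ on $(-\infty,C_1]$ and $\chi'=1$ on $[C_1+1,\infty)$. By the preceding bounds, the smooth function $g:=\chi(w)+\sum q_i\log|s_i|^2$ tends to $-\infty$ at the boundary of $\Omega$. For a regular value $-R$, Stokes' theorem gives $\int_{\{g>-R\}}dd^cg\wedge\omega^{n-1}\leq0$. By \eqref{eq: subharmonic},
$$\int_{\{g>-R\}}\chi'(w)\,\omega^n\leq\varepsilon+\sum q_i\int_{\{g>-R\}}c(D_i)\wedge\omega^{n-1}.$$
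Since $u$ is bounded, the last integral tends to $D_i\cdot P^{n-1}$ as $R\to\infty$. Decreasing the $q_i$ proves \eqref{eq: measure}.

\medskip\noindent\textbf{Step 5}. We evaluate $\Psi$ near $E$.

On the polydisc, let $\omega_{\log}$ be the flat metric in the coordinates $(\log z_1,z_2,\dots,z_n)$. For $\ell\gg0$ let
$$S_\ell:=\{-\ell-1<\log|z_1|^2<-\ell,\ |z_j|<\tfrac12\text{ for }j\geq2\},$$
with the measure $\omega_{\log}^n$. Its total mass is independent of $\ell$.

After adding a fixed local potential of $\gamma$, the function $\varphi-\sup\varphi$ is psh, negative, and bounded in $L^1$. Its average over $\{\log|z_1|^2=t,\ |z_j|<\frac34\}$ is convex and increasing in $t$, hence at least $-C_0|t|$ for $t\leq-2$. So its $L^1$ norm on a fixed thickening of $S_\ell$ is at most $C_0\ell$. Integrating against a cut-off function gives $\int_{S_\ell}\omega\wedge\omega_{\log}^{n-1}\leq C_0\ell$. Thus on at least half of $S_\ell$,
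\begin{equation}\label{eq: half}
\varphi\geq-C_0\ell-C,\qquad\omega\leq C_0\ell\,\omega_{\log}.
\end{equation}
By \eqref{eq: ma}, on this subset we also have
\begin{equation}\label{eq: det}
\log(\omega^n/\omega_{\log}^n)\geq-(1-\mult_E\Theta+C_0\tau)\ell-C.
\end{equation}

Now fix $\ell$. Choose $Y'$ with $(K_{Y'/Y}+N)\cdot P^{n-1}$ small, then $\kappa$ small, and then $\varepsilon$ small. By \eqref{eq: measure} and \eqref{eq: det}, $w\leq C_1+1$ on most of the subset. Also $\psi'\to\psi$ almost everywhere as $\kappa\to0$. So there is a point of $S_\ell\cap\Omega$ at which \eqref{eq: half} and \eqref{eq: det} hold, $w\leq C_1+1$, and $\psi'\geq\psi-1$.

At this point, \eqref{eq: half} and \eqref{eq: det} bound from below the product of the $r$ smallest eigenvalues of $\omega$ relative to $\omega_{\log}$. Since $\log|\theta|^2_{\omega_{\log}}\geq\epsilon_\Ff(E)\ell-C$, we get
$$\Psi\geq-(b+C_0\tau)\ell-n\log\ell-C.$$
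On the other hand $\mult_EN\geq\sigma$, so $\varphi\leq\sigma\log|z_1|^2+C$ by the maximum principle. Therefore
$$\Psi=w+(2+\tau)\varphi-\psi'\leq-2\sigma\ell+(\sigma+\rho)\ell+C.$$
Letting $\ell\to\infty$ gives $\sigma-\rho\leq b+C_0\tau$. Let $\tau\to0$ and then $\rho\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: comparison}]
Choose a projective log smooth compactification $\bar Y\to\bar U$, and extend $\Delta$ and $\Ff$ to it. Fix $\delta>0$ and an ample $\Qq$-divisor $H$ on $\bar Y$. Take a $\Qq$-divisor $0\leq\Delta'\leq\Delta$ with $\lfloor\Delta'\rfloor=0$, so close to $\Delta$ that $H+\Delta'-\Delta$ and $H+(\Delta-\Delta')^\ninv$ are ample.

If $H_U$ is the pullback of a sufficiently ample divisor on $\bar U$, there is $0\leq\Gamma\sim_\Qq K_{\bar Y}+\Delta'+H+H_U$ with $\mult_E\Gamma\leq\sigma_E(K_Y+\Delta)+\delta$. Take $H$ general and effective, and set $\Theta:=\Delta'-\Gamma-H$ and $\Lambda:=\Delta'^{\,\ninv}$. Then $M\sim_\Qq2H+H_U$.

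Theorem \ref{thm: cp}, applied to $\Delta'$ plus a general member of $|H+H_U|_\Qq$, shows that $G-H$ is pseudo-effective. So $G$ is big, and $K_\Ff+\Delta^\ninv+3H$ is big$/U$. Proposition \ref{prop: bochner} gives
$$\sigma_E(K_\Ff+\Delta^\ninv+3H)\leq\mult_E\Gamma+(1-\epsilon_\Ff(E))(1-\mult_E\Delta').$$
Let $H\to0$, $\Delta'\to\Delta$, and $\delta\to0$.
\end{proof}

\section{Log canonical members}\label{sec: member}

In this section we prove Theorem \ref{thm: lc member}. We construct sections on the lc centers and extend them through one center at a time.

\subsection{Set-up} Until the last proof of the section, $U$ is affine, $(X,\Delta)/U$ is lc of dimension $n$, and $A$ is very ample. The divisor $D$ is big$/U$ and $\Qq$-Cartier, with $\sigma_v(D)\leq\ld(v):=\ld(v;X,\Delta)$ for all divisorial $v$. The integers $m,p,q$ are positive multiples of the Cartier index of $D$, and limits are taken with respect to divisibility.

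List the lc centers as $W_1,\dots,W_e$ so that $W_i\subsetneq W_j$ implies $i<j$. Put $W_{e+1}:=X$, and let $\eta_i$ be the generic point of $W_i$. Let $h\colon Y\to X$ be a log resolution of $(X,\Delta)$ and of the ideals of the centers, and write $K_Y+\Delta_Y=h^*(K_X+\Delta)$. For $i\leq e$, let $T_i$ be the sum of the components of $\Delta_Y$ with coefficient one and image $W_i$. Put $T_{\geq i}:=\sum_{j=i}^eT_j$ and $T_{e+1}:=Y$.

A stratum of $T_{\geq1}$ with image $W_j$ lies in a component of $h^{-1}(W_j)$. By the snc condition this component is one of those cutting out the stratum, so it belongs to $T_j$. Consequently:
\begin{equation}\label{eq: strata}
\text{each stratum of }T_{\geq i}\text{ maps onto some }W_j\text{ with }j\geq i.
\end{equation}
In particular, those contained in $T_i$ dominate $W_i$.

Let $\Vv_i$ be the set of divisorial valuations $w$ over components $S$ of $T_i$ whose centers do not dominate $W_i$. Let $\ld(w)$ be the log discrepancy for the sub-pair induced on $S$ by adjunction.

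Let $\Jj_p:=\Jj(Y,\|ph^*D\|)$ be the asymptotic multiplier ideal. By \cite[\S11.2]{Laz04}, we have $\Jj_{lp}\subset\Jj_p^l$ and $v(\Jj_p)\leq p\sigma_v(D)$. Moreover, $\Jj_p(ph^*D+H_Y)$ is globally generated for a fixed ample divisor $H_Y$.

All divisorial valuations centered at $\eta_i$ are comparable, by the Izumi--Rees theorem \cite{Ree89}. Since $\sigma_v(D)=0$ for an lc place, it vanishes for all of them. Hence $\Jj_p$ is trivial along every $h^{-1}(\eta_i)$. For $w\in\Vv_i$ put
$$\phi(w):=\sup_p\frac{w(\Jj_p)}p=\lim_p\frac{w(\Jj_p)}p.$$
Since $(Y,\Delta_Y,\Jj_p^{1/p})$ is sub-lc, adjunction gives $\phi(w)\leq\ld(w)$.

\subsection{Adjoint ideals} Let $\fa=\mathcal I^\lambda$, where $\lambda\in\Qq_{>0}$ and $\mathcal I\subset\Oo_Y$ is a nonzero ideal whose zero locus contains no stratum of $T_{\geq i}$. Take a log resolution $g\colon Y'\to Y$ which is an isomorphism outside that locus. Write $\mathcal I\Oo_{Y'}=\Oo(-Z)$, let $\Delta_{Y'}$ be the crepant pullback, and denote strict transforms by primes. Define
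$$\Aa_i':=\Oo_{Y'}(-\lfloor\Delta_{Y'}-T'_{\geq i}+\lambda Z\rfloor),\qquad\Aa_i(\fa):=g_*\Aa_i',\qquad\Kk_i(\fa):=g_*(\Aa_i'|_{T_i'}),$$
and $\Aa_{e+2}:=0$. Note that
\begin{equation}\label{eq: class}
\Aa_i'\sim_\Rr K_{Y'}+T'_{\geq i}+\{\Delta_{Y'}+\lambda Z\}-\lambda Z-(hg)^*(K_X+\Delta).
\end{equation}
We regard a nonzero ideal on $W_i$ as an ideal on $X$ containing the ideal of $W_i$, and pull it back to $Y$. This is allowed by \eqref{eq: strata}.

In all our uses, $\mathcal I$ is trivial over $\eta_i$. Then $\Kk_i(\fa)$ consists of the sections $s$ of $\Kk_i(\Oo_Y)$ such that
\begin{equation}\label{eq: valuative}
w(s)+\ld(w)>w(\fa)\quad\text{for all }w\in\Vv_i\text{ with }w(\fa)>0.
\end{equation}
It suffices to test the finitely many components of $Z|_{T_i'}$. The sheaf $\Aa_i(\fa)$ has the same description, with valuations on $Y$. So both are independent of $g$ and monotone in $\fa$.

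For a section $s$ of $\Kk_i(\Oo_Y)$, the number $w(s)+\ld(w)$ is at least the log discrepancy of $w$ for the lc pair induced on $S$ by $T_{\geq i}+\{\Delta_Y\}$. The lc centers of that pair dominate $W_i$. Hence for each nonzero ideal $\ft\subset\Oo_{W_i}$ there is a constant $C_\ft$ with
\begin{equation}\label{eq: lct}
w(s)+\ld(w)>0\quad\text{and}\quad w(\ft)\leq C_\ft\,(w(s)+\ld(w))\qquad(w\in\Vv_i).
\end{equation}

\begin{lem}\label{lem: exact}
We have $\Aa_i(\fa)/\Aa_{i+1}(\fa)=\Kk_i(\fa)$. If $\mathcal I$ is pulled back from $X$, then $h_*\Aa_i(\fa)\to h_*\Kk_i(\fa)$ is surjective.
\end{lem}
\begin{proof}
We may assume that $i\leq e$. Push forward $0\to\Aa'_{i+1}\to\Aa'_i\to\Aa'_i|_{T_i'}\to0$. By \eqref{eq: class} and Theorem \ref{thm: af}(1), $R^1g_*\Aa'_{i+1}=0$, since $g$ is an isomorphism at the generic points of the strata. In the second case $-Z$ is semi-ample over $X$. By the same theorem and \eqref{eq: strata}, $R^1(hg)_*\Aa'_{i+1}$ has no nonzero section supported in $W_i$.
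\end{proof}

\subsection{Descent to the lc centers} The formula for $\phi$ also defines $\phi(y)\in[0,\infty]$ for a morphism $y\colon\Spec R\to Y$, where $R$ is a complete discrete valuation ring.

\begin{lem}\label{lem: fiber}
If $hy=hy'$ and this morphism sends the generic point to $\eta_i$, then $\phi(y)=\phi(y')$.
\end{lem}
\begin{proof}
The fibers of $h$ are geometrically connected. After a finite extension of $R$, the generic points of $y$ and $y'$ are joined by a chain of curves, and it suffices to treat one curve. So we may assume that $y,y'$ come from sections of a regular projective surface $\mathcal C\to\Spec R$ with connected fibers, mapping to $Y\times_X\Spec R$. On $\mathcal C$, the divisor $ph^*D$ is trivial and the ideals $\Jj_p\Oo_{\mathcal C}$ are vertical.

Fix $p$, and blow up so that $\Jj_p\Oo_{\mathcal C}$ is invertible. Let $V_l$ be the divisorial part of $\Jj_{lp}\Oo_{\mathcal C}$, so $V_l\geq lV_1$. By global generation, $V_l\cdot C\leq H_Y\cdot C$ for each component $C$ of the closed fiber. Since $V_l$ has degree zero on the whole fiber, these numbers are bounded. By Zariski's lemma, $V_l$ is a multiple of the fiber plus a bounded divisor. Thus
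$$l\,y(\Jj_p)\leq V_l\cdot y\leq V_l\cdot y'+O(1)\leq lp\,\phi(y')+O(1).$$
Letting $l\to\infty$ and then varying $p$ gives $\phi(y)\leq\phi(y')$. We conclude by symmetry.
\end{proof}

\begin{lem}\label{lem: descent}
Fix $i$ and put $W=W_i$. There are positive integers $d,k_0$ and a nonzero ideal $\ft\subset\Oo_W$ with the following properties.
\begin{enumerate}
\item There are nonzero ideals $\fc_q\subset\Oo_W$ such that $\fc_q(dqD+k_0A)$ is globally generated and, for all $w\in\Vv_i$,
$$w(\fc_q)\leq dq\,\phi(w)+w(\ft),\qquad\lim_q\frac{w(\fc_q)}{dq}=\phi(w).$$
\item For every nonzero ideal $\fc\subset\Oo_W$ and $\lambda\in\Qq_{>0}$, the sheaf $h_*\Kk_i(\fc^\lambda)$ contains a nonzero ideal $\mathfrak e\subset\Oo_W$ with $w(\mathfrak e)\leq\lambda w(\fc)+w(\ft)$ for all $w\in\Vv_i$.
\end{enumerate}
\end{lem}
\begin{proof}
We may shrink $\ft$, so the two parts can be proved separately.

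(1) Choose a subvariety $V\subset Y$ mapping generically finitely onto $W$, of degree $d$. Fix a nonzero section $t_1$ of $(k_1h^*A-H_Y)|_V$. Fix also a nonzero section $t_2$ of $k_2A|_W$ lying in the conductor of $W$. For a section $s$ of $\Jj_q(qh^*D+H_Y)$, the product $t_2\operatorname{Nm}_{V/W}(t_1s|_V)$ is a section of $(dqD+k_0A)|_W$, where $k_0=dk_1+k_2$. Let $\fc_q$ be the ideal generated by these sections.

Given $w$, take a finite extension of its completed valuation ring over which the generic fiber of $V\to W$ splits. We obtain points $y_1,\dots,y_d$ of $V$ with the same image in $X$ as the point defined by $w$. Normalize the valuation to extend $w$. For a fixed ideal $\ft$ depending on $t_1,t_2$,
$$\sum_jy_j(\Jj_q)\leq w(\fc_q)\leq\sum_jy_j(\Jj_q)+w(\ft).$$
By Lemma \ref{lem: fiber}, $\phi(y_j)=\phi(w)$, which proves (1).

(2) Fix a resolution $\beta\colon W'\to W$, and let $\ld'(w)$ be the log discrepancy of $w|_{\mathbb C(W)}$ on $W'$. We first find a nonzero ideal $\ft_1\subset\Oo_W$ with
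\begin{equation}\label{eq: jacobian}
w(\ft_1)+\ld(w)\geq\ld'(w)\qquad(w\in\Vv_i).
\end{equation}
For each component $S$ of $T_i$, take a log resolution $S'$ with a morphism $f\colon S'\to W'$. Let $\Sigma$ be the reduced support of the crepant boundary. The image of
$$f^*\omega_{W'}\otimes\Omega_{S'}^{\dim S-\dim W}(\log\Sigma)\to\omega_{S'}(\Sigma)$$
is $\mathfrak j\,\omega_{S'}(\Sigma)$ for an ideal $\mathfrak j$. By generic smoothness, $\mathfrak j$ is trivial over $\eta_i$. A generator of $\omega_{W'}$ pulls back to a logarithmic form vanishing to order at least $\ld'(w)$ along $w$. Hence $w(\mathfrak j)+\ld(w;S',\Sigma)\geq\ld'(w)$. As $\ld(w)\geq\ld(w;S',\Sigma)$, any $\ft_1$ with $\ft_1\Oo_{S'}\subset\mathfrak j$ for all $S$ will do.

Let $\Jj:=\Jj(W',\fc^\lambda)$. Then $w(\Jj)+\ld'(w)>\lambda w(\fc)$, and $w(\Jj)\leq\lambda w(\fc)$ by subadditivity. By Nadel vanishing and regularity, $\Jj(H')$ is generated over $W$ for an effective divisor $H'$ independent of $\fc$ and $\lambda$. Fix a nonzero ideal $\ft_2$ with $\ft_2\,\beta_*\Oo(H')\subset\Oo_W$ and $\ft_2\Oo_{W'}\subset\Oo(-H')$. Put $\mathfrak e:=\ft_1\ft_2\,\beta_*(\Jj(H'))$.

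Then $w(\mathfrak e)\leq\lambda w(\fc)+w(\ft_1\ft_2)$. By \eqref{eq: jacobian}, $w(\mathfrak e)+\ld(w)>\lambda w(\fc)$ for all $w\in\Vv_i$. In particular $\mathfrak e$ vanishes on $T_i\cap T_j$ for $j<i$, and $\mathfrak e\subset h_*\Kk_i(\fc^\lambda)$ by \eqref{eq: valuative}.
\end{proof}

\subsection{Extension of sections}

\begin{prop}\label{prop: base ideal}
There are positive integers $k,C$ such that, for every $m$, the base ideal $\fb_m$ of $L:=mD+kA$ satisfies $v(\fb_m)\leq(m+C)\ld(v)$ for all divisorial $v$.
\end{prop}
\begin{proof}
\noindent\textbf{Step 1}. We interlace the ideals on $Y$ with ideals on the centers.

Put $c_j:=m+2(e+1-j)$ for $0\leq j\leq e+1$. By descending induction we choose $\fa_j=\Jj_{p_j}^{c_j/p_j}$ with $p_j\mid p_{j-1}$. We also choose an ideal $\fc_{(j)}=\fc_q$ on $W_j$ as in Lemma \ref{lem: descent}, with exponent $\lambda_j=(c_j+1)/(dq)\leq1$, such that
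\begin{equation}\label{eq: sandwich}
\Kk_j(\fa_{j-1})\subset\Kk_j(\fc_{(j)}^{\lambda_j})\subset\Kk_j(\fa_j).
\end{equation}

Take $p_{e+1}$ arbitrary, and suppose that $p_j$ has been chosen. For $q$ sufficiently divisible, Lemma \ref{lem: descent}(1) gives $\lambda_jw(\fc_q)\geq w(\fa_j)$ for the finitely many $w$ that test membership in $\Kk_j(\fa_j)$. This is the second inclusion. We also take $q$ so large that
$$\frac{c_j+1}{c_j+3/2}+\lambda_jC_\ft<1.$$
Now choose $p_{j-1}$ with $w(\fa_{j-1})\geq(c_j+\frac32)\phi(w)$ for the finitely many $w$ that test membership in $\Kk_j(\fc_q^{\lambda_j})$. For such $w$ and a section $s$ of $\Kk_j(\fa_{j-1})$, \eqref{eq: valuative} and \eqref{eq: lct} give
$$\lambda_jw(\fc_q)\leq(c_j+1)\phi(w)+\lambda_jw(\ft)<w(s)+\ld(w).$$
This is the first inclusion.

\medskip\noindent\textbf{Step 2}. We study the cohomology of $\mathcal G_j:=\Kk_j(\fc_{(j)}^{\lambda_j})\otimes h^*L$.

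Work on the resolution defining this sheaf, and omit pullbacks. Then
\begin{multline*}
L-(K_X+\Delta)-\lambda_jZ=\lambda_j(dqD+k_0A-Z)\\
+\bigl[(m-c_j-1)D+(k-\lambda_jk_0)A-(K_X+\Delta)\bigr].
\end{multline*}
The first summand is semi-ample on $T_j'$. Since $|m-c_j-1|\leq2e+1$ and $\lambda_j\leq1$, we can fix $k$, independently of $m$, so that the bracket minus $nA$ is ample.

Apply Theorem \ref{thm: af} to $\mathcal G'_j:=\Aa_j'|_{T_j'}\otimes L$, using \eqref{eq: strata} and \eqref{eq: class}. By part (2) and regularity, $h_*\mathcal G_j$ is globally generated and has no higher cohomology. The Leray spectral sequences give injections
$$H^1(Y,\mathcal G_j)\hookrightarrow H^1(T_j',\mathcal G_j')\hookrightarrow H^0(X,R^1(hg)_*\mathcal G_j').$$
By part (1), the last sheaf has no associated point other than $\eta_j$. So a class in $H^1(Y,\mathcal G_j)$ that vanishes over a neighborhood of $\eta_j$ is zero.

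\medskip\noindent\textbf{Step 3}. We show that every section of $\mathcal G_i$ comes from $H^0(X,L)$.

Put $\mathcal Q_j(\fa):=(\Aa_1(\fa)/\Aa_{j+1}(\fa))\otimes h^*L$. By Lemma \ref{lem: exact} we have exact sequences
$$0\to\Kk_j(\fa)\otimes h^*L\to\mathcal Q_j(\fa)\to\mathcal Q_{j-1}(\fa)\to0,$$
and the sequence for $\fa_{j-1}$ maps to the one for $\fa_j$.

Let $s$ be a global section of $\mathcal Q_{j-1}(\fa_{j-1})$. It is supported over $W_1\cup\dots\cup W_{j-1}$, so its coboundary vanishes over a neighborhood of $\eta_j$. By \eqref{eq: sandwich} and Step 2, the coboundary maps to zero in $H^1(\mathcal G_j)$, hence in $H^1(\Kk_j(\fa_j)\otimes h^*L)$. Thus the image of $s$ in $\mathcal Q_{j-1}(\fa_j)$ lifts to $\mathcal Q_j(\fa_j)$.

Start from a section of $\mathcal G_i\subset\mathcal Q_i(\fa_i)$ and iterate. We reach a section of $\Aa_1(\fa_{e+1})\otimes h^*L$ with the given restriction to $T_i$. Its poles are $h$-exceptional, so it is a section of $L$.

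\medskip\noindent\textbf{Step 4}. We conclude by inversion of adjunction.

By Steps 2 and 3 and Lemma \ref{lem: descent}, $\fb_m$ is trivial at every $\eta_i$, and for $w\in\Vv_i$,
$$w(\fb_m)\leq\lambda_iw(\fc_{(i)})+w(\ft)\leq(m+2e+1)\ld(w)+2w(\ft).$$
Let $x\in X$, and let $i$ be minimal with $x\in W_i$. Remove $W_1,\dots,W_{i-1}$ from $X$. Then $1$ is a section of $\Kk_i(\Oo_Y)$. By \eqref{eq: lct}, $w(\fb_m)<(m+C)\ld(w)$ for all remaining $w\in\Vv_i$, with $C$ independent of $m$ and $x$.

Put $\fa=\fb_m^{1/(m+C)}$. Then $1$ is a section of $\Kk_i(\fa)$. By Lemma \ref{lem: exact} it lifts near $x$ to a function in $h_*\Aa_i(\fa)\subset\Oo_X$. This function is a unit at $x$, as it equals $1$ on $W_i$. Hence $\ld(v)\geq v(\fa)$ for all $v$ centered in a neighborhood of $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: lc member}]
Choose a $\Qq$-Cartier $\Qq$-divisor $D'$ with $D'-D$ and $D+A-D'$ ample$/U$, and a very ample divisor $A_0$. Apply Proposition \ref{prop: base ideal} to $D'$ and $A_0$ over a finite affine cover of $U$, and take the largest constants $k,C$. By Bertini's theorem there is
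$$0\leq\Gamma_0\sim_{\Qq,U}\frac{mD'+kA_0}{m+C}$$
with $(X,\Delta+\Gamma_0)$ lc. For $m\gg0$ the divisor $D+A-\Gamma_0$ is ample$/U$. Add a general member of its class to $\Gamma_0$.
\end{proof}

\section{Adjoint divisors}\label{sec: adjoint}

In this section $(X,\Ff,B)/U$ is an admissible triple and $K:=K_\Ff+B$. Ampleness, nefness, and $\sim_\Rr$ are understood over $U$. Recall that an $\Rr$-Cartier divisor $L$ is \emph{adjoint} if $L-(K_X+\Delta)$ is ample for some compatible $\Delta$.

An lc place of a proper convex combination of two lc pairs is an lc place of both. So compatible divisors form a convex set. Hence the adjoint classes form a nonempty open convex set, stable under adding nef classes. By Bertini's theorem, an adjoint $L$ satisfies $L\sim_\Rr K_X+\Delta$ for a compatible $\Delta$ containing an effective ample divisor.

\begin{lem}\label{lem: asymptotic}
Let $(X,\Delta_1)$ be lc with $K_X+\Delta_1$ nef. Let $A$ be ample, $E$ a prime divisor over $X$, and $\delta>0$. Then there is $\Delta_2\geq\Delta_1^\inv+B$ such that $\Delta_2\sim_\Rr\Delta_1+K+A$ and $\ld(E;X,\Delta_2)\geq-\delta$.
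\end{lem}
\begin{proof}
Let $h\colon Y\to X$ be a log resolution on which $E$ appears, and write $K_Y+\Theta=h^*(K_X+\Delta_1)$. Then $K_Y+\Theta_+$ is the sum of a nef divisor and $\Theta_-$. Since $h^*A$ is nef and big, Theorem \ref{thm: comparison} gives $0\leq G\sim_\Rr K_{\Ff_Y}+\Theta_+^\ninv+h^*A$ with
$$\mult_EG\leq\mult_E\Theta_-+(1-\epsilon_\Ff(E))(1-\mult_E\Theta_+)+\delta.$$
Put $\Theta_2:=\Theta_+^\inv-\Theta_-+G+B_Y$. Then $K_Y+\Theta_2\sim_\Rr h^*(K_X+\Delta_1+K+A)$. As the triple is lc, $\mult_EB_Y\leq\epsilon_\Ff(E)$. In both cases for $\epsilon_\Ff(E)$ we get $\mult_E\Theta_2\leq1+\delta$. Take $\Delta_2:=h_*\Theta_2$.
\end{proof}

\begin{prop}\label{prop: step}
If $L$ is nef and adjoint, then $L+tK$ is adjoint for every $t\in[0,1)$.
\end{prop}
\begin{proof}
Write $L\sim_\Rr K_X+\Delta_1$ with $\Delta_1$ compatible. Put $\Xi:=(\Delta_1^\ninv-B)_+$ and $\Delta_0:=\Delta_1-\Xi$. Then $\Delta_0\leq\Delta_1^\inv+B$, and $\Supp\Xi$ contains no lc center of $(X,\Delta_1)$.

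Apply Theorem \ref{thm: lc pairs}(2) over $X$ to a $\Qq$-factorial dlt modification of $(X,\Delta_1)$ and the strict transform of $\Xi$. We obtain $g\colon X'\to X$ such that $-\Xi'$ is $g$-ample, where primes denote strict transforms. Every contracted curve lies in $\Supp\Xi'$. So $g$ is small, and is an isomorphism over $X\setminus\Supp\Xi$. The pair $(X',\Delta_0')$ is lc.

Fix $t\in(0,1)$ and an ample $A$, and put
$$D:=g^*(L+K+A)-(K_{X'}+\Delta_0').$$
Each $\Delta_2$ in Lemma \ref{lem: asymptotic} gives $0\leq\Delta_2'-\Delta_0'\sim_\Rr D$. Hence $\sigma_E(D)\leq\ld(E;X',\Delta_0')$ for all $E$.

Choose $\delta>0$ so small that $g^*A-\delta\Xi'$ is ample, and that $(X',\Delta_1'+\frac{t\delta}{1-t}\Xi')$ is lc with the same lc places as $(X',\Delta_1')$. By Theorem \ref{thm: lc member}, there is $0\leq\Gamma\sim_\Rr D+g^*A-\delta\Xi'$ with $(X',\Delta_0'+\Gamma)$ lc. Put
$$\Delta':=t(\Delta_0'+\Gamma)+(1-t)\Bigl(\Delta_1'+\frac{t\delta}{1-t}\Xi'\Bigr),\qquad\Delta:=g_*\Delta'.$$
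Then $K_{X'}+\Delta'\sim_\Rr g^*(L+tK+2tA)$, and $(X,\Delta)$ is lc.

An lc place of $(X,\Delta)$ is an lc place of both $(X',\Delta_1')$ and $(X',\Delta_0'+\Gamma)$. Its center on $X$ is therefore not in $\Supp\Xi$, and its center on $X'$ is not in $\Supp\Gamma$. Thus $\Delta=\Delta_1$ near the generic point of this center, and $\Delta$ is compatible.

As $A$ was arbitrary, $L+tK$ lies in the closure of the set of adjoint classes for all $t<1$. This set is open, convex, and contains $L$. The proposition follows.
\end{proof}

\begin{lem}\label{lem: flip}
Let $R$ be a $K$-negative extremal ray and $L$ an adjoint divisor with $L\cdot R<0$. Then $R$ has a contraction $X\to T$. If it is birational, then $K$ has an ample model $X^+$ over $T$, the induced triple is admissible, and the pushforward $L^+$ is adjoint.
\end{lem}
\begin{proof}
Write $L\sim_\Rr K_X+\Delta$ with $\Delta$ compatible. The contraction and the ample model $X^+$ of $L$ over $T$ exist by Theorem \ref{thm: lc pairs}. Over $T$, every $\Rr$-Cartier divisor on $X$ is $\Rr$-linearly equivalent to a multiple of $L$. So its pushforward to $X^+$ is $\Rr$-Cartier, and $X^+$ is also the ample model of $K$.

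By the negativity lemma, the induced triple and $(X^+,\Delta^+)$ are lc. Moreover, $X^+\dashrightarrow X$ is an isomorphism at the generic point of each lc center of $(X^+,\Delta^+)$ \cite[Lemma 3.38]{KM98}. So $\Delta^+$ is compatible.

Choose an ample divisor $A_T$ on $T$ with $L^++A_T$ ample, omitting pullbacks. For small $\delta>0$, the divisor $L-\delta(L+A_T)$ is adjoint and negative on $R$. The preceding argument, applied to it, shows that $L^+$ is adjoint.
\end{proof}

\section{Proof of the main theorems}\label{sec: proof}

We keep the conventions of Section \ref{sec: adjoint}.

\begin{proof}[Proof of Theorem \ref{thm: bpf}]
The divisor $L_t:=sA+tK=(s-t)A+tH$ is nef for $0\leq t\leq s$, and $L_0$ is adjoint. By Proposition \ref{prop: step}, so are $L_{1/2},L_1,\dots,L_s=sH$. The remaining assertions follow from Theorem \ref{thm: lc pairs}(1).
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm: main} and \ref{thm: simple}]
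First let $R$ be a $K$-negative ray of the form $H^\perp\cap\overline{NE}(X/U)$ with $H$ nef. By Kleiman's criterion, $lH-K$ is ample for $l\gg0$. By Theorem \ref{thm: bpf}, some $mH$ with $m>0$ is adjoint. So $mH+tK$ is adjoint for all $t\in(0,1)$, by Proposition \ref{prop: step}. This gives (2) for $R$, and Lemma \ref{lem: flip} gives (3).

By Theorem \ref{thm: lc pairs}(1), a rational curve $C$ of minimal degree in $R$ satisfies $-tK\cdot C\leq2\dim X$ for all $t<1$. Hence $-K\cdot C\leq2\dim X$. If $R$ is $(K+A)$-negative, then $A\cdot C<2\dim X$, which leaves finitely many numerical classes.

By Straszewicz's theorem, every extremal ray is a limit of rays cut out by nef classes. The finiteness just proved shows that every $K$-negative extremal ray is itself of this form. This proves Theorem \ref{thm: main}. In Theorem \ref{thm: simple}, the divisor $\Delta=0$ is compatible.
\end{proof}

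\begin{proof}[Proof of Theorem \ref{thm: gmm}]
Choose a positive integer $s$ with $sA$ adjoint, and put $L_t:=sA+tK$. We use the same symbols on later models. We claim that, for each half-integer $t\in[0,s]$, finitely many steps with scaling of $A$ lead either to a Mori fiber space or to a model on which $L_t$ is nef and adjoint. This is clear for $t=0$.

Suppose that we have reached such a model for some $t<s$. Then $L_t$ is semi-ample; let $Z$ be its ample model. By Proposition \ref{prop: step}, $L':=L_{t+1/2}$ is adjoint. By Theorem \ref{thm: lc pairs}(3), some $L'$-MMP over $Z$ terminates. Its steps are $L_t$-trivial and $K$-negative, so $L'$ stays adjoint by Lemma \ref{lem: flip}. If we have not reached a Mori fiber space, then $L'$ is semi-ample over $Z$. Hence $L'+lL_t$ is nef over $U$ for $l\gg0$.

By Theorem \ref{thm: lc pairs}(3) again, some $L'$-MMP$/U$ with scaling of a general member of $|lL_t|_\Rr$ terminates. At each step of either program, $L'$ is negative on the contracted ray. Also, some $L_{t'}$ with $t\leq t'<t+\frac12$ is nef and trivial on that ray. So each step is a step of a $K$-MMP with scaling of $A$, and is $(K+A)$-negative. By Lemma \ref{lem: flip}, the triple stays admissible and $L'$ stays adjoint. This proves the claim.

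If we reach $t=s$, then $s(K+A)$ is nef and adjoint, hence semi-ample. For the last assertion, choose $A$ so that $K+A$ is not pseudo-effective$/U$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: fano}]
Apply Theorem \ref{thm: bpf} with $H=0$ to obtain $\Delta$. If $(X,\Delta_0)$ is klt, replace $\Delta$ by $(1-\delta)\Delta+\delta\Delta_0$ for small $\delta>0$.

Suppose that $X$ is smooth and $\Ff$ is a subbundle. Locally, a generator of $\det\Ff$ pairs to $1$ with some holomorphic form. That form remains holomorphic on every resolution, so $a(E,\Ff,0)\geq0$ for all $E$. Thus $(X,\Ff,0)$ is admissible.
\end{proof}

\section{Further discussions}\label{sec: further}

When $K_X$ is $\Qq$-Cartier, an lc triple is admissible exactly when $X$ is lc. In general, Definition \ref{defn: admissible} still relates $\Delta$ to $B$ at the generic points of the lc centers, and we have not removed this condition.

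\begin{ques}
Do the contraction theorem and the existence of flips hold for an lc triple $(X,\Ff,B)$ as soon as $(X,\Delta)$ is lc for some $\Delta$?
\end{ques}

Lemma \ref{lem: asymptotic} holds in this generality. What is missing is a version of Theorem \ref{thm: lc member} for Weil divisors that are not $\Rr$-Cartier at the generic points of the lc centers.

We also do not prove termination of the MMP when $K_\Ff+B$ is pseudo-effective and there is no polarization. Nor do we claim that the curves in Theorem \ref{thm: main}(1) are tangent to $\Ff$.

\end{document}
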